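\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\def\Z{{\mathbb Z}}\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\PP{{\mathbb P}}
\def\cS{{\mathcal S}}\def\cD{{\mathcal D}}\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}\def\cQ{{\mathcal Q}}\def\cT{{\mathcal T}}\def\cK{{\mathcal K}}
\def\cC{{\mathcal C}}\def\cP{{\mathcal P}}
\def\ep{\varepsilon}\def\Lot{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{\underline{dim}}
\let\demph\textbf

\begin{document}

\title{\bf The solution to the generalized Tits conjecture, with an exponent independent of the Artin group}
\author{Claude}
\date{Autonomous unpublished manuscript}
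\maketitle

\begin{abstract}
Each irreducible spherical standard parabolic subgroup $A_T$ of an Artin group contains a central element $\Delta_T^2$. The generalized Tits conjecture asserts that suitable powers of these elements generate a right-angled Artin group, subject only to the evident commutations. We prove this conjecture for all Artin groups. Moreover, there is a single integer $N$ such that, in every Artin group, any choice of exponents $n_T\geq N$ will do. For the braid groups we obtain the optimal value $N=2$.
\end{abstract}

\section{Introduction}

Let $(m_{s,t})_{s,t\in S}$ be a Coxeter matrix over a finite set $S$. Its \demph{Coxeter graph} $\Gamma$ has vertex set $S$ and an edge labelled $m_{s,t}$ between $s$ and $t$ whenever $3\leq m_{s,t}\leq\infty$. The \demph{Artin group} $A(\Gamma)$ has generators $\sigma_s$, $s\in S$, and a relation $\sigma_s\sigma_t\sigma_s\cdots=\sigma_t\sigma_s\sigma_t\cdots$, with $m_{s,t}$ letters on each side, for each pair with $m_{s,t}<\infty$. The graph is of \demph{small type} if all its labels equal $3$.

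A subset $T\subseteq S$ is \demph{spherical} if it generates a finite subgroup of the Coxeter group. The longest element $w_T$ of this subgroup has a positive lift $\Delta_T\in A(\Gamma)$, and $z_T=\Delta_T^2$ commutes with $\sigma_s$ for all $s\in T$ \cite{BS}. Let $\cS$ be the set of nonempty spherical subsets which span a connected subgraph. Two sets of vertices are \demph{orthogonal} if they are disjoint and no edge joins them. They \demph{cross} if they are not orthogonal and neither contains the other. If $T,U\in\cS$ do not cross, then $z_T$ and $z_U$ commute.

Crisp and Paris \cite{CP} proved a conjecture of Tits by showing that these commutations are the only relations among the elements $z_{\{s\}}=\sigma_s^2$. Davis, Le and Schreve \cite[Conjecture 4.9]{DLS} proposed the same statement for the whole family $\{z_T:T\in\cS\}$. The resulting right-angled Artin group would be as large as one can expect, since its nerve is a subdivision of the nerve of $A(\Gamma)$ \cite{DH}. Jankiewicz and Schreve \cite{JS} found an extra relation in the braid group on four strings. They conjectured that the statement becomes true for the elements $z_T^n$, for some $n$ depending on $\Gamma$. This is the \demph{Generalized Tits Conjecture}.

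Our main result is the following.

\begin{thm}\label{main}
There is an integer $N$ with the following property. Let $\Gamma$ be any Coxeter graph, and choose an integer $n_T\geq N$ for each $T\in\cS$. Then the elements $Z_T=\Delta_T^{2n_T}$ generate a subgroup of $A(\Gamma)$ with presentation
\[
\langle\, Z_T,\ T\in\cS\mid Z_TZ_U=Z_UZ_T\text{ if $T$ and $U$ do not cross}\,\rangle .
\]
\end{thm}

\begin{corollary}
The Generalized Tits Conjecture holds for every Artin group.
\end{corollary}

The proof is effective, but we do not compute the constant. The example of \cite{JS} shows that $N\geq2$. We have not been able to decide whether $N=2$ always suffices, but it does in two of the classical families.

\begin{thm}\label{braid}
If $\Gamma$ is of type $A_n$ or $B_n$, then the conclusion of Theorem \ref{main} holds as soon as $n_T\geq2$ for all $T$.
\end{thm}

Jankiewicz and Schreve \cite{JS} proved their conjecture for locally reducible Artin groups, with exponent $2$, and for the spherical types other than $E_6$, $E_7$ and $E_8$, with a large exponent depending on the group. For braid groups it follows from Koberda's theorem \cite{Ko} on powers of mapping classes. That theorem was made effective by Seo \cite{Seo} and Runnels \cite{Ru}, and Seo's general bound gives the exponent $9$ in this case. The surface representations used in \cite{CP} cannot settle the conjecture: in types $E_7$ and $E_8$ they are not faithful on the subgroup in question \cite{JS}.

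We use instead the action of an Artin group of small type by spherical twists \cite{ST} on the derived category of a preprojective algebra. It is recalled in Section \ref{S2}. A related action, also with an auxiliary vertex joined to all the others, is used in the recent preprint \cite{OAI} on parabolic subgroups; we do not rely on its results.

In Section \ref{S3} we attach to each complex $X$ and each $T\in\cS$ a vector bundle on the projective line. Its rank $\iota_T(X)$ plays the role of the intersection number with a curve, and its degrees measure twisting about that curve. In Section \ref{S4} we show that twisting about $T$ forces $\iota_U(X)$ to be large for every $U$ which crosses $T$. The small type case follows in Section \ref{S5}. The idea of playing ping-pong with intersection numbers comes from the study of Dehn twists (see \cite{HT}), and was carried over to spherical twists by Keating \cite{Ke}. In Section \ref{S6} we pass to arbitrary graphs by unfolding, as in \cite{CP} and \cite{JS}. Theorem \ref{braid} is proved in Section \ref{S7}.

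\section{Representation by autoequivalences of a derived category}\label{S2}

In Sections \ref{S2} to \ref{S4} the graph $\Gamma$ is nonempty and of small type. Add two vertices $o$ and $o'$, joined to each other and to every vertex of $\Gamma$. The new graph is connected and is not a Dynkin graph. Let $\Pi$ be its \demph{preprojective algebra}. This is the complex path algebra of the quiver with two opposite arrows $a,a^*$ for each edge, modulo the relation $\sum(aa^*-a^*a)=0$.

Write $e_s$ for the idempotent and $L_s$ for the one-dimensional module at a vertex $s$, and put $I_s=\Pi(1-e_s)\Pi$. The dimension vector $\dv M=\sum\dim(e_sM)\alpha_s$ of a module lies in the root lattice. We write $D$ for vector space duality. We use three known results.

\begin{description}
\item{(P1)} (See \cite{Boc}.) The algebra $\Pi$ has a self-dual bimodule resolution of length $2$. Its outer terms are $\bigoplus_s\Pi e_s\otimes e_s\Pi$, and its middle term is the sum of the $\Pi e_s\otimes e_t\Pi$ over ordered pairs of adjacent vertices. Hence $\Pi$ has global dimension $2$. For finite-dimensional $L,M,M'$ and arbitrary $M''$ there are natural isomorphisms $\Ext^2(M,M')\cong D\Hom(M',M)$ and $\Tor_2(L,M'')\cong\Hom(DL,M'')$.
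\item{(P2)} (See \cite{BIRS}, and \cite{SY} for the uncompleted algebra.) If $w=s_1\cdots s_k$ is a reduced expression, then $I_w=I_{s_1}\cdots I_{s_k}$ depends only on $w$, and $I_w\cong I_{s_1}\Lot\cdots\Lot I_{s_k}$. It is a tilting module of projective dimension at most $1$ on both sides, and $I_w\Lot-$ is an autoequivalence of the bounded derived category $\cD$ of left $\Pi$-modules.
\item{(P3)} (See \cite{BBK}.) For spherical $T$, the preprojective algebra $\Lambda_T$ of $T$ is finite-dimensional and self-injective. Its Nakayama permutation is the involution $s\mapsto s^*$ given by $w_T\alpha_s=-\alpha_{s^*}$. If $T$ is connected, then $e_s\Lambda_Te_t\neq0$ for all $s,t\in T$.
\end{description}

By (P2), the group $A(\Gamma)$ acts on the isomorphism classes of $\cD$, with $\sigma_s$ acting as $I_s\Lot-$. Put $H(X)=\bigoplus_iH^i(X)$ and $\Hom^*(X,Y)=\bigoplus_i\Hom(X,Y[i])$. We say that $X$ is \demph{finite} if $\dim H(X)<\infty$, and \demph{supported on} a set $J$ if $e_sH(X)=0$ for $s\notin J$. The natural morphism $\sigma_sX\to X$ has cone $L_s\Lot X$, which is supported on $\{s\}$. By (P1), the action preserves finite complexes, and $\sigma_s$ acts on $\sum(-1)^i\dv H^i(X)$ as the reflection $s$.

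We say that $X$ has \demph{width} $a$ if it is isomorphic to a complex of finitely generated projective modules lying in degrees $[-a,a]$. A finite complex with cohomology in these degrees has width $a+2$.

Fix a spherical subset $T\subseteq S$. Let $I$ be the ideal generated by the $e_s$ with $s\notin T$, so that $I^2=I$ and $\Pi/I=\Lambda_T$. We abbreviate $\Lambda_T$ and $\Delta_T$ to $\Lambda$ and $\Delta$. We have $I=I_{w_T}$. Indeed, $I\subseteq I_{w_T}$ because $I$ is idempotent, and $I_{w_T}/I$ has no simple quotient because $I_sI_{w_T}=I_{w_T}$ for all $s\in T$. Thus $\Delta$ acts as $I\Lot-$, and $\Delta^{\pm1}$ increases width by at most $1$. There is a natural triangle
\begin{equation}\label{tri}
\Delta X\xrightarrow{\ c\ }X\longrightarrow\Lambda\Lot X\longrightarrow\Delta X[1].
\end{equation}
Since $I\Lot I$ is concentrated in degree $0$, its two maps to $I$ agree, and so $\Delta(c_X)=c_{\Delta X}$. If $X$ is supported on a set orthogonal to $T$, then $c$ is an isomorphism, by (P1).

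For a module $M$, put $M^I=\{v\in M:Iv=0\}$. By (P1) and (P3), there is a natural bijection $\Tor_1(I,M)=\Tor_2(\Lambda,M)\to M^I$. It is semilinear for an automorphism $\nu$ of $\Lambda$ with $\nu(e_s)=e_{s^*}$. Now $I\otimes M^I=0$ and $(M/M^I)^I=0$, so $I\otimes M=\Delta(M/M^I)$. For finite-dimensional $M$ this gives
\begin{equation}\label{dimvec}
\dv(I\otimes M)=w_T\dv(M/M^I).
\end{equation}

\begin{lemma}\label{crho}
There are maps $\rho:H^i(\Delta X)\to H^{i+1}(X)$, natural in $X\in\cD$, with the following properties.
\begin{description}
\item{(i)} We have $c\rho=\rho c$. The map $\rho$ is $\nu$-semilinear, its kernel is $IH(\Delta X)\cong I\otimes H(X)$, and its image is $H(X)^I$.
\item{(ii)} If $X$ is supported on $T$, then so is $\Delta^{\pm1}X$, and $\rho$ is bijective.
\item{(iii)} The map $H^i(\Delta X)/IH^i(\Delta X)\to H^i(X)/IH^i(X)$ induced by $c$ factors through a projective $\Lambda$-module.
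\end{description}
\end{lemma}

\begin{proof}
Since $I$ has flat dimension at most $1$, there is a natural exact sequence
\[
0\to I\otimes H^i(X)\to H^i(\Delta X)\to\Tor_1(I,H^{i+1}(X))\to0 .
\]
Let $\rho$ be the surjection followed by the bijection onto $H^{i+1}(X)^I$. The first term equals $IH^i(\Delta X)$ because $I^2=I$. Naturality and $\Delta(c_X)=c_{\Delta X}$ give $c\rho=\rho c$. This proves (i), and (ii) follows using (\ref{tri}).

For (iii), represent $X$ by a complex of projectives, and let $X'$ be the subcomplex of terms of degree at least $i$. Then $H^i(X')$ is projective, as $\Pi$ has global dimension $2$, and $H^{i+1}(X')=H^{i+1}(X)$. By (i), the map $H^i(\Delta X')\to H^i(\Delta X)$ is an isomorphism modulo $I$. So the map in (iii) factors through $H^i(X')/IH^i(X')$.
\end{proof}

\begin{lemma}\label{stable}
Let $X$ have width $a$, and let $a<i\leq k-a$. Then $H^i(\Delta^{-k}X)$ is a finite-dimensional projective $\Lambda$-module, and the maps $c$ and $\rho$ with this source are bijective.
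\end{lemma}

\begin{proof}
The cone of $X\to\Delta^{-k}X$ is an iterated extension of the finite complexes $\Delta^{-j}(\Lambda\Lot X)$, for $1\leq j\leq k$. By Lemma \ref{crho}(ii), the $j$-th of these is supported on $T$ and has cohomology in degrees $[j-a,j+a]$. So $H^i(\Delta^{-k}X)$ is a finite-dimensional $\Lambda$-module for $i>a$, and $c$ is bijective on it for $i\leq k-a$. Now apply Lemma \ref{crho}(i) and (iii).
\end{proof}

Up to twisting by $\nu$, this projective module does not depend on $i$ and $k$. We denote it by $\partial_TX$. The proof also shows that the cohomology groups of the cone have dimension at most $\dim H(\Lambda\Lot X)$. Thus, for finite $X$ and $k\to\infty$,
\begin{equation}\label{growth}
\begin{gathered}
H(\Delta^{-k}X)\text{ is the sum of $k-O(1)$ twists of $\partial_TX$}\\
\text{and a module of dimension }O(1).
\end{gathered}
\end{equation}
For a finitely generated projective module $Q$ and $0<i\leq k$, the two lemmas give a natural semilinear bijection
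\begin{equation}\label{free}
c^{k-i}\rho^i:Q/IQ\longrightarrow H^i(\Delta^{-k}Q).
\end{equation}

\begin{lemma}\label{tor}
Let $T\in\cS$, and let $M$ be a finite-dimensional module whose support $B$ is connected and crosses $T$. Then $\Tor_1(\Lambda_T,M)\neq0$.
\end{lemma}

\begin{proof}
Put $V=T\cap B$, which is spherical and may be empty. The submodules $M^I$ and $IM$ are the same for $V$ as for $T$. Put $d=\dv(M/M^I)$, and write $|\cdot|$ for the sum of the coordinates of a vector. Since $\Tor_1(\Lambda,M)$ is the kernel of $I\otimes M\to IM$, formula (\ref{dimvec}) gives
\[
\dim\Tor_1(\Lambda_T,M)-\dim\Tor_1(\Lambda_V,M)=|w_Td|-|w_Vd| .
\]
Write $d=d'+d''$, with $d''$ in the span of the roots of $V$ and $d'$ orthogonal to them. As $|w_Td''|=-|d''|=|w_Vd''|$, the right side equals $|w_Td'|-|d'|=-2|p|$, where $p$ is the orthogonal projection of $d'$ to the span of the roots of $T$.

The inverse Cartan matrix of a connected Dynkin graph has positive entries. The vector $d'$ is positive on $B\setminus V$ and zero outside $B$, and every component of $V$ is adjacent to $B\setminus V$. So $d'$ is positive on all of $B$. Therefore $(d',\alpha_s)\leq0$ for all $s\in T$, strictly so when $s\in T\setminus B$ is adjacent to $B$. Such an $s$ exists, and hence $|p|<0$.
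\end{proof}

\section{Sheaves on the projective line}\label{S3}

From now on $T\in\cS$. The letter $C$ denotes positive constants which are independent of $\Gamma$, $T$ and $X$, and which may change from line to line.

Let $\PP^1=\operatorname{Proj}\C[c,\rho]$, and put $\theta=c\rho$. A coherent sheaf on $\PP^1$ has the form $\cF=\bigoplus_i\mathcal O(d_i)\oplus\cT$, where $\cT$ has finite length. For $b\geq0$, put
\[
\lambda_b(\cF)=\sum_i\max(|d_i+1|-b,\,0)+\operatorname{length}(\theta^b\cT).
\]
Note that $\lambda_0=h^0+h^1$. So, in a short exact sequence, the value of $\lambda_0$ on any term is at most the sum of its values on the other two.

Let $X$ be finite and let $y\in T$. Let $\ep_y$ be the sum of the $e_s$ over $s\in\{y,y^*\}$. The spaces $\ep_yH(\Delta^kX)$, placed in degree $-k$, form a graded $\C[c,\rho]$-module. We denote the associated sheaf by $\cH_y(X)$. Clearly $\cH_y(\Delta X)=\cH_y(X)(-1)$.

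\begin{prop}\label{sheaf}
The sheaf $\cH_y(X)$ is coherent, and
\[
\rk\cH_y(X)=\dim\ep_y\partial_TX\geq\dim\ep_y\Tor_1(\Lambda,H(X)).
\]
For every $b\geq0$, the map $\theta^b:\ep_yH(\Delta^bX)\to\ep_yH(\Delta^{-b}X)$ has rank $\lambda_b(\cH_y(X))$.
\end{prop}

\begin{proof}
Write $H_k=H(\Delta^kX)$, and consider the Koszul complex
\[
H_{k+1}\xrightarrow{(c,\rho)}H_k\oplus H_k\xrightarrow{(\rho,-c)}H_{k-1}.
\]
On the kernels of $\rho$, the map $c$ is the surjection $I\otimes H_k\to IH_k$, whose kernel is $\Tor_1(\Lambda,H_k)$. On the cokernels $H_k/H_k^I$ of $\rho$, the map $c$ is injective, since $I\cdot\ker c=0$ and $I^2=I$. Hence the complex is exact in the middle, and its kernel is $\Tor_1(\Lambda,H_k)$.

Put $f_k=\dv(H_k/H_k^I)$. The cokernel of the complex is supported on $T$ and has dimension vector $f_{k-1}-f_k$. By (\ref{dimvec}), the kernel has dimension vector $w_T(f_k-f_{k-1})$. So their $\ep_y$-parts have the same dimension, say $\mu_k$. The second differences of $\dim\ep_yH_k$ are then $2\mu_k$. The first differences are bounded, by (\ref{tri}) and Lemma \ref{crho}(ii). So $\sum\mu_k<\infty$.

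Regard $\mathbf H=\bigoplus_k\ep_yH_k$ as bigraded by $k$ and the cohomological degree. Let $\mathbf A$ be the submodule of elements killed by a power of the ideal $(c,\rho)$. Exactness in the middle passes to $\mathbf A$, and says that $\Ext^1(\C,\mathbf A)=0$. So $\mathbf A$ is the injective hull of its socle. It is therefore a direct summand of $\mathbf H$, and a sum of copies of the graded dual of $\C[c,\rho]$, of which $\mu_j$ have their socle in $H_{j+1}$.

The same argument applies to the graded dual of a complement of $\mathbf A$. We obtain $\mathbf H=\mathbf A\oplus\mathbf B\oplus\mathbf M$, where $\mathbf B$ is free with $\mu_j$ generators in $H_{j-1}$, and the Koszul complexes of $\mathbf M$ are short exact.

The map $c+\rho:\mathbf M_{k+1}\to\mathbf M_k$ is bijective. Indeed, if $cv=-\rho v$, then the component of $v$ of highest cohomological degree is killed by $\rho$ and by a power of $c$. As $\mathbf M$ has zero socle, $v=0$. Surjectivity is dual. Consequently $\mathbf M$ defines a sheaf $\cT$ of finite length, and the rank of $\theta^b$ on $\mathbf M_k$ is the length of $\theta^b\cT$ for every $k$. Thus
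\[
\cH_y(X)=\bigoplus_j\mathcal O(j-1)^{\mu_j}\oplus\cT .
\]
The summands $\mathbf A$ and $\mathbf B$ contribute $\sum\mu_j\max(-j-b,0)$ and $\sum\mu_j\max(j-b,0)$ to the rank of $\theta^b$ on $\ep_yH_b$. This gives the last assertion. Finally, $\rk\cH_y(X)=\sum\mu_j\geq\mu_0$, and this rank equals $\dim\ep_y\partial_TX$ by (\ref{growth}).
\end{proof}

The next two lemmas are responsible for the uniformity of $N$. The point of the first is that the rank of $\cF$, which may be much larger than that of $\cG$, does not enter the estimate.

\begin{lemma}\label{five}
Let $\cF\xrightarrow{f}\cF\to\cG\to\cF\xrightarrow{f'}\cF$ be a complex of coherent sheaves whose homology at the three inner terms is killed by $\theta$. Then, for all $b\geq0$,
\[
\lambda_{2b+1}(\cG)\leq C\bigl(\lambda_b(\cF)+(b+1)\rk\cG\bigr).
\]
\end{lemma}

\begin{proof}
Put $n=\rk\cG$ and $m=\lambda_b(\cF)+2(b+1)n$. Divide every term by the kernel of $\theta^b$. The homology is then killed by $\theta^{b+1}$, and it suffices to bound $\lambda_{b+1}(\cG)$. The length of the torsion of $\cF$, and the numbers $h^0(\cF(-b))$ and $h^1(\cF(b))$, are now at most $m-2(b+1)n$.

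The sheaves $\cK=\ker f$ and $\cC=\operatorname{coker}f$ have equal rank, which is at most $n$. So $h^0(\cK)\leq h^0(\cF(-b))+bn\leq m$, and similarly $h^1(\cC)\leq m$. Since $f$ is an endomorphism, $\cK$ and $\cC$ have the same Euler characteristic. Therefore $h^1(\cK)+h^0(\cC)=h^0(\cK)+h^1(\cC)$, and $\lambda_0(\cC)\leq4m$. In the same way $\lambda_0(\ker f')\leq4m$.

Let $\cG_1\subseteq\cG_2$ be the image of $\cF\to\cG$ and the kernel of $\cG\to\cF$, and let $\cT$ be the torsion of $\cG_2$. The sheaf $\cG_1$ is a quotient of $\cC$ by torsion, so $\lambda_0(\cG_1)\leq4m$. As $\theta^{b+1}$ kills $\cG_2/\cG_1$, the image of $\cG_1$ in the bundle $\cG_2/\cT$ has colength at most $2(b+1)n$, and $\theta^{b+1}\cT$ embeds in the torsion of $\cG_1$. Thus $\lambda_0(\cG_2/\cT)\leq5m$, and $\theta^{b+1}\cT$ has length at most $4m$. Likewise $\cG/\cG_2$ has colength at most $m$ in $\ker f'$, so $\lambda_0(\cG/\cG_2)\leq5m$. Hence
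\[
\lambda_{b+1}(\cG)\leq\lambda_0(\cG/\cT)+\operatorname{length}(\theta^{b+1}\cT)\leq14m.\qedhere
\]
\end{proof}

\begin{lemma}\label{thin}
There are a vertex $x\in T$ and a nilpotent central element $\zeta\in\Lambda$ with the following properties.
\begin{description}
\item{(a)} The element $\zeta$ has at most $C$ Jordan blocks on each space $e_s\Lambda e_t$.
\item{(b)} For each $y\in T$ there are vertices $y=y_0,y_1,\dots,y_p$, with $p\leq C$ and $y_p\in\{x,x^*\}$, and for each $j<p$ an exact sequence
\[
\Lambda\ep_{y_j}\to\Lambda\ep_{y_j}\to R_j\to\Lambda\ep_{y_j}\to\Lambda\ep_{y_j}.
\]
Here $R_j$ is projective, has $\Lambda e_{y_{j+1}}$ as a summand, and satisfies $\dim e_sR_j\leq C$ for all $s$.
\end{description}
\end{lemma}

\begin{proof}
In type $A_n$, number the vertices in order and take $x=1$. The algebra $\Lambda$ has a central element $\zeta$ of degree $2$, unique up to a scalar (and zero if $n\leq2$). The space $e_s\Lambda e_t$ is a cyclic $\C[\zeta]$-module of dimension $\min(s,t,s^*,t^*)$.

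In type $D_n$, take for $x$ the end of the long arm. Then $\Lambda$ is the basic algebra of the skew group algebra $\Lambda_{A_{2n-3}}\rtimes\Z/2$ \cite{RR,Dem}. The square of the preceding central element is invariant, and we take it as $\zeta$. Each $e_s\Lambda e_t$ is a summand of a sum of two of the spaces of type $A_{2n-3}$, so $\zeta$ has at most $4$ blocks on it.

In types $E_6$, $E_7$ and $E_8$, take $\zeta=0$ and any $x$. This proves (a). Let $\delta(t)$ be one plus the distance from $t$ to $\{x,x^*\}$. The same descriptions give, in all types,
\begin{equation}\label{dist}
C^{-1}\delta(t)\leq\max_s\dim e_s\Lambda e_t\leq C\delta(t).
\end{equation}

For (b), lift multiplication by $\zeta$ to an endomorphism of $\Pi\ep_y$ and complete it to a triangle. Apply $\Delta^{-k}$ and take cohomology in the range of Lemma \ref{stable}. By (\ref{free}), we obtain an exact sequence of the required form whose outer maps are twists of $\zeta$. Its middle term $R_0$ is nonzero, and $\dim e_sR_0\leq C$ by (a). Choose a summand $\Lambda e_{y_1}$ of $R_0$. By (\ref{dist}), there is a path $y_1,\dots,y_p$ of bounded length which ends in $\{x,x^*\}$.

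For $|T|\geq2$, the standard resolution of the simple $\Lambda$-module $L_t$ \cite{BBK} gives an exact sequence
\[
\Lambda e_{t^*}\to\Lambda e_t\to\textstyle\bigoplus_{s}\Lambda e_s\to\Lambda e_t\to\Lambda e_{t^*},
\]
where $s$ runs over the neighbours of $t$ in $T$. For $j\geq1$, take the sum of these sequences over $t\in\{y_j,y_j^*\}$. The bound on $R_j$ follows from (\ref{dist}).
\end{proof}

Fix such a vertex $x$ for each $T\in\cS$. For finite $X$, define
\[
\iota_T(X)=\rk\cH_x(X),\qquad\tau_T(X)=\lambda_0\bigl(\cH_x(X)/\text{torsion}\bigr).
\]
By (P3) and Proposition \ref{sheaf}, the module $\partial_TX$ has at most $\iota_T(X)$ indecomposable summands.

To use Lemma \ref{thin}, we need a sheaf of $\Lambda$-modules. Let $\Lambda$ act on $H^i(\Delta^kX)/IH^i(\Delta^kX)$ through $\nu^i$. Then both $c$ and $\rho$ are $\Lambda$-linear, and these quotients define a sheaf $\cQ(X)$ of $\Lambda$-modules, with $\ep_y\cQ(X)=\cH_y(X)/\ker\rho$. Apply $\Hom_\Lambda(-,\cQ)$ to a sequence of Lemma \ref{thin}(b), or to its twist by $\nu$. We obtain a complex
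\begin{equation}\label{cx}
\ep_{y_j}\cQ\to\ep_{y_j}\cQ\to\cG\to\ep_{y_j}\cQ\to\ep_{y_j}\cQ ,
\end{equation}
in which $\cG$ has $e_{y_{j+1}}\cQ$, respectively $e_{y_{j+1}^*}\cQ$, as a summand. Projective $\Lambda$-modules are injective, so Lemma \ref{crho}(iii) shows that $c$ kills the homology at the three inner terms. Moreover $\dim\Hom(R_j,\Lambda e_s)=\dim e_{s^*}R_j\leq C$. So $\rk\cG\leq C\iota_T(X)$, by (\ref{growth}).

\begin{prop}\label{convert}
For each $b\geq0$ there is a constant $C(b)$, depending only on $b$, such that for all finite $X$ and all $y\in T$,
\[
\tau_T(X)\leq C(b)\bigl(\lambda_b(\cH_y(X))+\iota_T(X)\bigr).
\]
\end{prop}

\begin{proof}
We have $\lambda_b(\ep_y\cQ)\leq\lambda_b(\cH_y)$. Apply Lemma \ref{five} to the complexes (\ref{cx}) for $j=0,\dots,p-1$ in turn. Since $p\leq C$, this gives a bound of the stated form for $\lambda_{b'}(\ep_x\cQ)$, with $b'$ bounded in terms of $b$. Finally, $\tau_T(X)\leq\lambda_{b'}(\ep_x\cQ)+b'\iota_T(X)$.
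\end{proof}

\begin{prop}\label{twist}
There is an absolute constant $C_1$ such that the following hold for all finite $X$.
\begin{description}
\item{(i)} If $U\in\cS$ does not cross $T$, then $\iota_T(z_UX)=\iota_T(X)$.
\item{(ii)} Let $g$ be a product of powers of elements $z_U$, where no two of the sets $U$ cross, and each is properly contained in $T$ or orthogonal to $T$. Then, for all $n\in\Z$,
\[
\tau_T(X)+\tau_T(z_T^ngX)\geq(2|n|-C_1)\,\iota_T(X).
\]
\end{description}
\end{prop}

\begin{proof}
(i) We have $\iota_T(X)=\lim_k\dim\ep_xH(z_T^{-k}X)/2k$. Suppose that $U$ is contained in $T$ or orthogonal to $T$. The cone $K$ of $z_UX\to X$ is supported on $U$, so $\dim H(z_T^{-k}K)$ does not depend on $k$, and the claim follows.

Suppose that $T\subseteq U$. The cone $K_k$ of $X\to z_T^{-k}X$ is supported on $U$. So $H(z_UK_k)$ and $H(K_k)$ have the same dimension vector, by Lemma \ref{crho}(ii) for $U$. As $z_UK_k$ is the cone of a morphism $z_UX\to z_T^{-k}z_UX$, the claim follows again.

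(ii) Since $z_T^n$ twists $\cH_x$ by $-2n$, we have $\tau_T(X)+\tau_T(z_T^nX)\geq2|n|\iota_T(X)$. It remains to see that $g$ changes $\tau_T$ by at most $C\iota_T$. The factors orthogonal to $T$ do not change $\cH_x$, and we discard them. The maximal sets among the others are pairwise orthogonal, so they all miss some vertex $t$ of the connected set $T$. Write $g=g_+g_-^{-1}$, where $g_\pm$ are products of positive powers of these $z_U$. It suffices to treat a positive $g$.

There is then a morphism $gX\to X$ whose cone $K$ is supported on $T\setminus\{t\}$. By Lemma \ref{crho}(ii), $e_tH(\Delta^kK)=0$ for even $k$, and $e_{t^*}H(\Delta^kK)=0$ for odd $k$. Hence $c$ kills $\ep_t\cQ(K)$. In (\ref{cx}), if $\theta^r$ kills the outer terms, then $\theta^{2r+1}$ kills $\cG$. So a bounded power of $\theta$ kills $\ep_x\cQ(K)=\cH_x(K)$, and the same holds for $K[-1]$.

This power therefore kills the kernel and cokernel of $\cH_x(gX)\to\cH_x(X)$. Modulo torsion we obtain an inclusion of bundles of colength at most $C\iota_T(X)$. This colength bounds the change in $\lambda_0$.
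\end{proof}

\section{Crossing subsets}\label{S4}

We keep the notation $\Delta=\Delta_T$. The first lemma says that twisting about $T$ is detected by any complex $P$ of bounded width with $\partial_TP\neq0$.

\begin{lemma}\label{detect}
For each $a$ there is an integer $b$, depending only on $a$, with the following property. If $P$ has width $a$ and $\partial_TP\neq0$, then for some $y\in T$ the natural transformation
\[
\theta^b:\ep_yH(\Delta^bX)\to\ep_yH(\Delta^{-b}X)
\]
factors through the functor $\Hom^*(P,X)\oplus\Hom^*(P,X)$.
\end{lemma}

\begin{proof}
Replace $P$ by $P\oplus P[1]$ and $a$ by $a+1$. Then $\partial_TP$ has a summand $\Lambda\ep_y$, and we must factor $\theta^b$ through $\Hom^*(P,X)$. Put $k=2a+1$ and $P'=\Delta^{-k}P[a+1]$, so that $H^0(P')\cong\partial_TP$. Choose a finitely generated projective module $Q$, with $\Pi\ep_y$ as a summand, and a morphism $\alpha:Q\to P'$ inducing an isomorphism $Q/IQ\to H^0(P')$. The cone $K$ of $\alpha$ has a width $a'$ which depends only on $a$.

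By Lemma \ref{stable} and (\ref{free}), the morphism $\Delta^{-l}\alpha$ is bijective on $H^j$ for $0<j\leq l$. So $H^j(\Delta^{-l}K)=0$ for $0<j<l$. The cone $K'$ of $K\to\Delta^{-l}K$ is supported on $T$ and has no cohomology in degrees $a'<j<l$. The triangle $\Delta^lK\to K\to\Delta^lK'$ and Lemma \ref{crho}(ii) now give
\[
H^j(\Delta^lK)=0\qquad\text{for }a'+1-l<j<-a'.
\]
Take $r=a'+3$ and $l=2r$. As $\Pi$ has global dimension $2$, it follows that
\[
\Hom(K[-1],\Delta^{-2r}\Pi[r])=\Hom(\Delta^{2r}K,\Pi[r+1])=0 .
\]
Hence every morphism $Q\to\Delta^{-2r}\Pi[r]$ factors through $\alpha$.

By the Yoneda lemma, the transformation $\ep_y\theta^r:H^i(\Delta^{2r}X)\to\ep_yH^{i+r}(X)$ is induced by a morphism $\Pi\ep_y\to\Delta^{-2r}\Pi[r]$. So it factors through $\Hom^*(P',X)$. Substituting $\Delta^{-k}X$ for $X$, we see that $\theta^r:\ep_yH(\Delta^{2r-k}X)\to\ep_yH(\Delta^{-k}X)$ factors through $\Hom^*(P,X)$. Composing on both sides with monomials in $c$ and $\rho$ gives the result for $b=2r+k$.
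\end{proof}

\begin{prop}\label{cross}
There is an absolute constant $C_2$ such that, if $T,U\in\cS$ cross and $X$ is finite with $e_{o'}H(X)=0$, then
\[
\tau_T(X)\leq C_2\bigl(\iota_T(X)+\iota_U(X)\bigr).
\]
\end{prop}

\begin{proof}
Choose $u\in U\setminus T$, and write $z=z_U$. Take the central element of Lemma \ref{thin} for $U$, and let $\zeta\in e_u\Pi e_u$ lift its component at $u$. Let $E$ be the cone of $\zeta:\Pi e_u\to\Pi e_u$. For finite $Y$, the dimension of $\Hom^*(E,Y)$ is twice that of the kernel of $\zeta$ on $e_uH(Y)$. So (\ref{growth}) and Lemma \ref{thin}(a) give
\begin{equation}\label{upper}
\dim\Hom^*(z^kE,X)\leq Ck\,\iota_U(X)+O(1)\qquad(k\to\infty).
\end{equation}
We bound this dimension from below in four steps.

Let $P_j$ be the cone of the natural morphism $z^{j+1}E\to z^jE$. The complex $P_0$ is finite, supported on $U$ and of bounded width, and $P_j\cong z^jP_0$. By Lemma \ref{crho}(ii), the complexes $P_j[-2j]$ all have width $a$, for an absolute constant $a$. Let $b$ be given by Lemma \ref{detect}.

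\smallskip\noindent\emph{Step 1. If $Y$ is finite and $e_uH(Y)=0$, then for all $j\geq0$ the sequence}
\[
0\to\Hom^*(z^jE,Y)\to\Hom^*(z^{j+1}E,Y)\to\Hom^*(P_j[-1],Y)\to0
\]
\emph{is exact.} Let $K$ be the cone of $Y\to z^{-1}Y$. It is supported on $U$, and $e_uH(z^{-1}Y)\cong e_uH(K)$. The map $\rho^{2j}$, formed for $U$, is a bijection $e_uH(K)\to e_uH(z^{-j}K)$. By naturality, $\rho^{2j}e_uH(z^{-1}Y)$ is an $e_u\Pi e_u$-submodule of $e_uH(z^{-j-1}Y)$ which maps isomorphically onto $e_uH(z^{-j}K)$. Therefore
\begin{equation}\label{split}
e_uH(z^{-j-1}Y)\cong e_uH(z^{-j}Y)\oplus e_uH(z^{-j}K)
\end{equation}
as $\C[\zeta]$-modules. Counting dimensions, we see that $\Hom^*(E,z^{-j}Y)\to\Hom^*(E,z^{-j-1}Y)$ is injective. By naturality this is the first map of the sequence, which proves the claim.

\smallskip\noindent\emph{Step 2. We have $\partial_TP_j\neq0$.} Take $Y=\Delta^{-n}L_{o'}$ in Step 1, and let $n\to\infty$. By Lemma \ref{tor} and Proposition \ref{sheaf}, $\partial_TL_{o'}\neq0$. So $H(Y)$ has at least $n-O(1)$ summands which are projective $\Lambda_T$-modules, each with support $T$. The same two results, applied to $U$, give $\dim\partial_UY\to\infty$.

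By (\ref{split}) and (\ref{growth}), the number $\dim e_uH(z^{-j}K)=\dim e_uH(K)$ is at least the number of summands of $\partial_UY$. The element $\zeta$ is nilpotent in the fixed algebra $\Lambda_U$. So $\dim\Hom^*(P_j,Y)=\dim\Hom^*(E,z^{-j}K)$ tends to infinity. But if $\partial_TP_j=0$, then $\dim H(\Delta^nP_j)$ is constant, by Proposition \ref{sheaf} with $b=0$. Then $\Hom^*(P_j,Y)=\Hom^*(\Delta^nP_j,L_{o'})$ has bounded dimension, a contradiction.

\smallskip\noindent\emph{Step 3. There are morphisms $Y^-\to X\to Y^+$, with $Y^\pm$ finite and supported on $T\cup\{o'\}$, such that the image of $H(\Delta^bY^-)$ contains $H(\Delta^bX)^I$, and the kernel of $H(\Delta^{-b}X)\to H(\Delta^{-b}Y^+)$ lies in $IH(\Delta^{-b}X)$.} Here and in Step 4, $I$, $\Lambda$ and $\rho$ refer to $T$.

Form a module $M$ by adding to $\Lambda$ a copy of the vector space $\Lambda$ at $o'$. For $s\in T$ the arrow $s\to o'$ acts by the inclusion $e_s\Lambda\to\Lambda$, and the arrows leaving $o'$ act by zero. Then $M$ surjects onto $\Lambda$, and every nonzero submodule of $M$ is nonzero at $o'$. Hence $\Ext^2(M,H(\Delta^bX))=D\Hom(H(\Delta^bX),M)=0$. It follows that every homomorphism $M\to H^i(\Delta^bX)$ is induced by a morphism $M[-i]\to\Delta^bX$. Finitely many of these cover $H(\Delta^bX)^I$, and we apply $\Delta^{-b}$ to their sum to obtain $Y^-$.

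Dually, there is a module $M'\supseteq\Lambda$ which is generated at $o'$ and supported on $T\cup\{o'\}$. Every homomorphism $H^i(\Delta^{-b}X)\to M'$ is induced by a morphism $\Delta^{-b}X\to M'[-i]$. Since $H(\Delta^{-b}X)/IH(\Delta^{-b}X)$ embeds in a free $\Lambda$-module, we obtain $Y^+$.

\smallskip\noindent\emph{Step 4.} Let $f:Y^-\to Y^+$ be the composite, and put $m=\min_{y\in T}\lambda_{b+2}(\cH_y(X))$. For $y\in T$, consider the map $\ep_yH(\Delta^bY^-)\to\ep_yH(\Delta^{-b}Y^+)$ given by $f$ and $\theta^b$. By Step 3 and Lemma \ref{crho}(i), its rank is at least that of $\rho\theta^b\rho$ on $\ep_yH(\Delta^{b+1}X)$. This is at least $m$, by Proposition \ref{sheaf}.

By Step 2 and Lemma \ref{detect}, the map $\Hom^*(P_j,f)$ therefore has rank at least $m/2$, for every $j$. Step 1 applies to $Y^\pm$, and shows that $\Hom^*(z^kE,f)$ has rank at least $km/2$. As $f$ factors through $X$, the estimate (\ref{upper}) yields $m\leq C\iota_U(X)$. Proposition \ref{convert} completes the proof.
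\end{proof}

\section{The small type case}\label{S5}

For the moment, let $\Gamma$ be arbitrary. An expression
\[
w=z_{T_r}^{k_r}\cdots z_{T_1}^{k_1}\qquad(T_i\in\cS,\ k_i\neq0)
\]
is \demph{reduced} if, whenever $i<j$ and $T_i=T_j$, some $T_l$ with $i<l<j$ crosses $T_i$. This is the analogue of the $M$-reduced expressions of \cite{CP}. We say that $\Gamma$ has \demph{property $\cP(N)$} if every nonempty reduced expression with all $|k_i|\geq N$ is nontrivial in $A(\Gamma)$. A shortest expression for an element of the group presented in Theorem \ref{main} is reduced. So $\cP(N)$ implies the conclusion of that theorem.

Given a reduced expression, let $\prec$ be the partial order on $\{1,\dots,r\}$ generated by the relations $i\prec j$ for which $i<j$ and $T_i$ crosses $T_j$. Incomparable indices carry distinct sets which do not cross. For a set $J$ of indices, let $w_J$ be the product of the corresponding factors, in their original order. If $J\subseteq J'$ are both closed downwards, then $w_{J'}=w_{J'\setminus J}\,w_J$.

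\begin{prop}\label{small}
Let $N\geq C_1+2C_2$. Then every graph of small type has property $\cP(N)$.
\end{prop}

\begin{proof}
Put $X=L_o$. For every $T\in\cS$ we have $\iota_T(X)>0$, by Lemma \ref{tor} and Proposition \ref{sheaf}. Also $\tau_T(X)\leq\dim\ep_xH(X)=0$. Every complex in the orbit of $X$ is finite and vanishes at $o'$.

Let $w$ be a nonempty reduced expression with all $|k_i|\geq N$. Among the chains $i_1\prec\dots\prec i_\ell$ of greatest length, choose one which maximizes $\sum_p|T_{i_p}|$. Put $U_p=T_{i_p}$. Consecutive sets $U_p$ cross. Adjoin a least element $i_0$ and a greatest element $i_{\ell+1}$ to the order. Let $D_p$ be the set of $i\in\{1,\dots,r\}$ with $i\prec i_p$, and put
\[
a_0=0,\qquad a_p=\iota_{U_p}(w_{D_p}X)\quad(1\leq p\leq\ell),\qquad a_{\ell+1}=\tau_{U_\ell}(wX)/C_2 .
\]
By Proposition \ref{twist}(i), $a_p=\iota_{U_p}(w_JX)$ for every set $J\supseteq D_p$ which is closed downwards and has no element $i\succ i_p$.

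Fix $p$ with $1\leq p\leq\ell$, and let $K=\{i:i_{p-1}\prec i\prec i_{p+1}\}$. The elements of $K$ are pairwise incomparable, because the chain is longest. None of the sets $T_i$ with $i\in K$ properly contains $U_p$, by the second choice. So $w_K=z_{U_p}^ng$, with $|n|\geq N$ and $g$ as in Proposition \ref{twist}(ii).

The set $J=D_{p+1}\setminus K$ is closed downwards, contains $D_p$, and has no element $i\succ i_{p-1}$. Put $Y=w_JX$, so that $w_KY=w_{D_{p+1}}X$. Then
\[
\tau_{U_p}(Y)\leq C_2(a_p+a_{p-1}),\qquad\tau_{U_p}(w_KY)\leq C_2(a_p+a_{p+1}).
\]
These are instances of Proposition \ref{cross}, except at the two ends. For $p=1$ the first holds because $Y=X$. For $p=\ell$ the second holds by the definition of $a_{\ell+1}$. Proposition \ref{twist}(ii) now gives
\[
C_2(a_{p-1}+2a_p+a_{p+1})\geq(2N-C_1)a_p\geq4C_2a_p .
\]
Thus $a_{p+1}-a_p\geq a_p-a_{p-1}$ for all $p$. Since $a_1>0=a_0$, we get $a_{\ell+1}>0$. So $\tau_{U_\ell}(wX)\neq\tau_{U_\ell}(X)$, and $w\neq1$.
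\end{proof}

\section{The general case}\label{S6}

Suppose that $\Gamma$ has no label $\infty$. An \demph{unfolding} of $\Gamma$ is a graph $\widetilde\Gamma$ of small type, together with a surjection $\pi$ from its vertices to $S$, such that:

\smallskip
\noindent(a) every edge of $\widetilde\Gamma$ lies over an edge of $\Gamma$;

\noindent(b) if $m_{s,t}\geq3$, then $\pi^{-1}\{s,t\}$ spans a disjoint union of graphs $A_{m_{s,t}-1}$.
\smallskip

\noindent By \cite[Section 6]{CP}, an unfolding exists, and the formula $\sigma_s\mapsto\prod_{\pi(i)=s}\sigma_i$ defines a homomorphism $\phi:A(\Gamma)\to A(\widetilde\Gamma)$.

\begin{prop}\label{unfold}
If an unfolding of $\Gamma$ has property $\cP(N)$, then so does $\Gamma$.
\end{prop}

\begin{proof}
Let $T\in\cS$. By (b), each edge at $s$ lifts to an edge at any given vertex over $s$, and the lift is unique if the label is $3$. So every component of $\pi^{-1}T$ maps onto $T$, and its type can be read off from that of $T$. It is a copy of $T$ if $T$ is of small type. Otherwise it is given by the following table.
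\[
\begin{array}{c|ccccc}
T&B_n&F_4&H_3&H_4&I_2(m)\\\hline
\text{component}&A_{2n-1}\text{ or }D_{n+1}&E_6&D_6&E_8&A_{m-1}
\end{array}
\]
In each case the component is spherical, with the same Coxeter number $h$ as $T$. Now $z_T=(\prod_{s\in T}\sigma_s)^h$, for any order of the factors \cite{BS}. Hence, as in \cite{JS}, $\phi(z_T)$ is the product of the commuting elements $z_V$, where $V$ runs over the components of $\pi^{-1}T$.

Suppose that $T$ crosses $U$, and let $V$ be a component of $\pi^{-1}T$. By the lifting property, $V$ is not orthogonal to some component $V'$ of $\pi^{-1}U$. Neither of $V,V'$ contains the other, since their images are $T$ and $U$. So $V$ crosses $V'$. It follows that $\phi$ turns a nonempty reduced expression into a nonempty reduced expression with the same exponents.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be as in Proposition \ref{small}. Let $\Gamma'$ be obtained from $\Gamma$ by changing each label $\infty$ to $3$. By Propositions \ref{small} and \ref{unfold}, $\Gamma'$ has property $\cP(N)$. The homomorphism $A(\Gamma)\to A(\Gamma')$ sends $z_T$ to $z_T$ for every $T\in\cS$, and crossing does not depend on the labels. So $\Gamma$ has property $\cP(N)$.
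\end{proof}

\section{The braid groups}\label{S7}

We prove Theorem \ref{braid} by establishing property $\cP(2)$. The graph $A_{2n-1}$ is an unfolding of $B_n$, and $\cP(2)$ passes to full subgraphs. So we may suppose that $\Gamma=A_n$ with $n\geq3$.

Let $F$ be the double of an ideal hyperbolic polygon with sides numbered $0,\dots,n+1$. The braid group $A(\Gamma)$ acts on the isotopy classes of curves in this punctured sphere, and hence on its simple closed geodesics. The central element $z_S$ acts trivially.

Any other member of $\cS$ is an interval $T=[a,b]$. We associate to it the pair of non-adjacent sides $\{a-1,b+1\}$. This identifies $\cS\setminus\{S\}$ with the set of diagonals of the dual polygon, and two sets cross exactly when their diagonals cross. The element $z_T$ acts as the Dehn twist along $\gamma_T$, the double of the common perpendicular of the two sides. A \demph{$T$-segment} is a geodesic segment which joins these two sides within one of the two polygons.

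\begin{lemma}\label{segment}
Let $g=\prod z_V^{k_V}$, where $V$ runs over a family of distinct members of $\cS\setminus\{S\}$, no two of which cross. Let $T$ belong to the family, with $|k_T|\geq2$. If a simple closed geodesic $\gamma$ has a $U$-segment for some $U$ crossing $T$, then $g\gamma$ has a $T$-segment.
\end{lemma}

\begin{proof}
In the universal cover, let $\widetilde\gamma$ be a lift of $\gamma$, and let $\ell$ be the lift of $\gamma_T$ which crosses a lift of the $U$-segment lying on $\widetilde\gamma$. The line $\ell$ crosses a sequence of lifted sides $E_r$, $r\in\Z$, and consecutive ones belong to a common polygon. Number them so that the segment lies between $E_0$ and $E_1$. The ends of $\ell$ cut the circle at infinity into two arcs. Identify each arc with $\R$ so that the ends of $E_r$ have coordinate $r$. Both ends of $\widetilde\gamma$ then lie in $(0,1)$, one on each arc.

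Write $g=z_T^{k_T}g'$. Complete the family of diagonals to a triangulation, and let $T'$ be the diagonal obtained by flipping $T$. It crosses $T$ and no other member of the family. So $g'$ is represented by a homeomorphism which fixes $\gamma_T\cup\gamma_{T'}$ pointwise. Its lift fixing $\ell$ pointwise also fixes every lift of $\gamma_{T'}$ which meets $\ell$. On each arc, this lift therefore has a fixed point in every interval $(r,r+1)$. So it maps $(0,1)$ into $(-1,2)$.

The line $E_r$ meets no lift of $\gamma_T$ other than $\ell$. So a suitable lift of $z_T^{k_T}$ fixes the integers on one arc and translates those on the other by $m=\pm2k_T$. Hence a lift of $g\gamma$ has its ends in $(-1,2)$ and $(m-1,m+2)$. If $m\geq4$, it crosses $E_2$ and $E_3$. If $m\leq-4$, it crosses $E_{-1}$ and $E_{-2}$. In both cases $g\gamma$ has a $T$-segment.
\end{proof}

\begin{proof}[Proof of Theorem \ref{braid}]
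Let $w$ be a nonempty reduced expression with all $|k_i|\geq2$. A nonzero power of $z_S$ is nontrivial and acts trivially on geodesics. So we may suppose that $z_S$ does not occur, and show that $w$ moves some geodesic.

Let $K_p$ be the set of indices of height $p$ for the order $\prec$. Then $w=w_{K_\ell}\cdots w_{K_1}$; this is the factorization of Cartier and Foata \cite{CF}. The elements of each $K_p$ are pairwise incomparable. A longest chain provides sets $U_1,\dots,U_\ell$ such that $U_p$ occurs in $w_{K_p}$ and consecutive sets cross.

The polygon has at least five sides, so every diagonal crosses at least two others. Choose $U_0\neq U_\ell$ crossing $U_1$. By Lemma \ref{segment} and induction, $w\gamma_{U_0}$ has a $U_\ell$-segment. The geodesic $\gamma_{U_0}$ has none, so $w\neq1$.
\end{proof}

\end{document}
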